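# Robust and non-robust bifurcations in several complex variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $k,d\ge2$, the bifurcation locus in the space of degree $d$ endomorphisms of $\mathbb P^k$ is not the closure of its interior. This answers a question of Dujardin. In contrast, heterodimensional cycles can be made robust. Every coindex one cycle between periodic saddles of an automorphism of $\mathbb C^N$ can be stabilized, and a nondegenerate one can be stabilized inside any holomorphic family that breaks it. Finally, robust cycles with any possible pair of indices occur for quadratic automorphisms of $\mathbb C^N$. This answers a question of Biebler with the optimal degree.

## 1. Introduction

Biebler [Bi1] recently constructed robust heterodimensional cycles for polynomial automorphisms of $\mathbb C^3$. This is one of several constructions of robust bifurcations in holomorphic dynamics. We address the question behind them: which bifurcations can be made robust by a small holomorphic perturbation?

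### Bifurcations that cannot be made robust

Let $\mathrm{End}_d^k$ be the space of degree $d$ endomorphisms of $\mathbb P^k$. For $g\in \mathrm{End}_d^k$, let $\nu_g$ be the equilibrium measure, $J_g$ its support, and $L(g)$ the sum of its Lyapunov exponents. Following Berteloot, Bianchi and Dupont [BBD], put
$$T_{\rm bif}=dd^cL,\qquad \mathrm{Bif}=\operatorname{supp}T_{\rm bif}.$$
Maps outside $\mathrm{Bif}$ are called *stable*.

For $k=1$, stable maps are dense [MSS, Ly]. For $k\ge2$, Dujardin [Du1] proved that $\mathrm{Bif}$ has nonempty interior. He asked there, and again in his ICM address [Du2, Question 2.10]:

> Is the bifurcation locus in $\mathrm{End}_d^k$ the closure of its interior?

The known results point towards a positive answer.

- The closure of the interior contains the polynomial product maps of $\mathbb C^2$ with a neutral cycle in one factor (Taflin [Ta]), and Lattès maps of large degree (Biebler [Bi2]).
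- The support of the bifurcation measure has nonempty interior (Gauthier, Taflin and Vigny [GTV]; see also [GT]).
- For skew products over a fixed polynomial, all nonzero powers of $T_{\rm bif}$ have the same support, provided the base is not a power or Chebyshev map and its Julia set is not totally disconnected (Astorg and Bianchi [AB]).

We show that the answer is negative in every dimension and degree.

**Theorem A.** *For all $k,d\ge2$ there is an open set $\Omega\subset\mathrm{End}_d^k$ such that $\mathrm{Bif}\cap\Omega$ is nonempty and nowhere dense. Moreover $T_{\rm bif}\wedge T_{\rm bif}=0$ on $\Omega$. In particular,*
$$\overline{\operatorname{int}\mathrm{Bif}}\ne\mathrm{Bif}\qquad\text{and}\qquad \operatorname{supp}T_{\rm bif}^2\ne\mathrm{Bif}.$$

### Bifurcations that can be made robust

A *basic set* is a transitive, locally maximal hyperbolic set. Its *index* is its complex unstable dimension. Two basic sets of different indices form a *heterodimensional cycle* if the unstable set of each meets the stable set of the other. The *coindex* is the difference of the indices. The cycle is *robust* if it persists, for the hyperbolic continuations, under all small holomorphic perturbations.

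Suppose $f$ has a cycle between periodic saddles $P$ and $Q$. A perturbation of $f$ *stabilizes* this cycle if it has a robust cycle between one of the two saddles and a basic set homoclinically related to the other.

For real diffeomorphisms, coindex one cycles generate robust cycles. This is due to Bonatti and Díaz [BD2] in the $C^1$ topology, and to Li and Turaev [LT] in higher regularity. Some real cycles nevertheless cannot be stabilized [BD3]. These theorems do not apply here: complex coindex one is real coindex two, and our perturbations must be holomorphic.

For holomorphic automorphisms, the best result I know is the existence theorem of [Bi1]. Its examples have indices $1$ and $2$ in $\mathbb C^3$ and have unknown degree, and [Bi1] asks for an explicit degree. Blenders in low degree were used earlier to obtain robust tangencies [Bi3].

**Theorem B.** *Let $f\in\mathrm{Aut}(\mathbb C^N)$ have a coindex one heterodimensional cycle between two periodic saddles. Then there are polynomial automorphisms $\Phi$ of Jacobian $1$, arbitrarily close to the identity, such that $\Phi\circ f$ stabilizes the cycle.*

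No genericity is assumed in Theorem B, but the perturbation may raise the degree. For cycles that are *nondegenerate* (Definition 4.2, which also defines a number $\alpha$), one can stay inside a given family.

**Theorem C.** *Let $f=f_0$ have a nondegenerate cycle between periodic points $P,Q$ of indices $u+1,u$. Let $(f_\mu)$ be a holomorphic family that breaks the cycle.*

1. *If the $f_\mu$ are automorphisms of a complex manifold, there are parameters $\mu_j\to0$ such that $f_{\mu_j}$ stabilizes the cycle.*
2. *Suppose the family is $\mathrm{End}_d^k$, the point $P\in J_f$ is repelling, $|\alpha|>1$, and $W^s_{\rm loc}(Q)$ is not contained in the postcritical set. Then $f\in\overline{\operatorname{int}\mathrm{Bif}}$.*

**Theorem D.** *Let $N\ge3$ and $1\le i<j\le N-1$. There is a polynomial automorphism of $\mathbb C^N$ of degree $2$ with a robust heterodimensional cycle between a fixed point of index $i$ and a basic set of index $j$.*

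So the main corollary of [Bi1] holds for every $d\ge2$. Sinks and sources of automorphisms cannot belong to cycles, so Theorem D covers all possible pairs of indices.

Section 2 proves Theorem A and is independent of the later sections. Unless stated otherwise, norms are maximum norms. We write $\mathbb D$ for the open unit disc.

## 2. Proof of Theorem A

We construct an open set of maps for which a totally invariant compact set containing $J_g$ meets the critical hypersurface in at most one point. The one-variable counting argument of [MSS, Ly] then applies. The underlying principle is that partially hyperbolic sets without strong unstable connections behave like lower-dimensional systems; compare Bonatti and Crovisier [BC].

### 2.1. Preliminaries

We use the following known facts.

**(F1)** [DS] We have $d^{-kn}(g^n)^*\nu\to\nu_g$ for every smooth probability measure $\nu$. The set $J_g$ is totally invariant and depends lower semicontinuously on $g$. The function $L$ is continuous and plurisubharmonic (psh).

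**(F2)** [BrD, BDM] The map $g^n$ has $d^{kn}+o(d^{kn})$ fixed points, counted with multiplicity. All but $o(d^{kn})$ of them are repelling and lie in $J_g$. Moreover
$$L(g)=\lim_{n\to\infty}\frac1{n\,d^{kn}}\sum_{g^n(x)=x,\ x\text{ repelling}}\log|\det Dg^n(x)|.$$

**(F3)** [BBD, Theorem 1.1] Let $M\subset\mathrm{End}_d^k$ be a ball disjoint from $\mathrm{Bif}$, and let $g_0\in M$.

- (a) Every repelling periodic point in $J_{g_0}$ continues holomorphically over $M$ as a repelling periodic point.
- (b) For $\nu_{g_0}$-almost every $x$, there is a holomorphic map $\chi:M\to\mathbb P^k$ with $\chi(g_0)=x$ such that $\chi(g)$ never lies in the grand orbit of the critical set of $g$.

**Lemma 2.1.** *A hyperbolic periodic orbit of $g\in\mathrm{End}_d^k$ with exactly one eigenvalue in $\mathbb D$ attracts a critical point.*

*Proof.* Let $x$ be a point of the orbit, $n$ its period, and $\gamma\in\mathbb D$ the eigenvalue. Let $S$ be the set of points attracted to the orbit, and suppose $S$ contains no critical point. Then $\gamma\neq0$. Since $S$ is totally invariant, it contains no critical value of $g^n$.

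Linearizing the stable curve gives a nonconstant holomorphic map $\phi:r\mathbb D\to S$ with $\phi(0)=x$ and $g^n(\phi(t))=\phi(\gamma t)$. Lifting $t\mapsto\phi(\gamma t)$ through $g^n$ extends $\phi$ to $(r/|\gamma|)\mathbb D$. Repeating this extends $\phi$ to $\mathbb C$.

Let $T$ be the Green current of $g$ and put $\tau=\phi^*T$. Since $g^*T=dT$, we have $d^n\tau(R\mathbb D)=\tau(|\gamma|R\mathbb D)$ for all $R$. Hence $\tau=0$. The homogeneous Green function is therefore harmonic along any lift of $\phi$ to $\mathbb C^{k+1}\setminus\{0\}$. Multiplying the lift by a nonvanishing entire function, we can make the Green function vanish along it. This lift is bounded, hence constant, a contradiction. ∎

### 2.2. The open set

Use coordinates $(z,w)\in\mathbb C\times\mathbb C^{k-1}$. Write $w^d=(w_1^d,\dots,w_{k-1}^d)$ and $\mathbf 1=(1,\dots,1)$. Let $Z=\{\zeta:\zeta^d=\mathbf 1\}$. Choose an affine function $\ell(w)$ with
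$$\ell(\mathbf 1)=0,\qquad |\ell(\zeta)-\ell(\zeta')|\ge5\quad\text{for distinct }\zeta,\zeta'\in Z.$$

Let $p(z)=z^2$ if $d=2$, and $p(z)=z^2(1-(2z)^{d-2})$ if $d\ge3$. The root $0$ of $p$ is double. The other roots are simple and have modulus $1/2$. Put $q(z)=Rp(z)+z$ and
$$E_\zeta=\{z:|q(z)+\ell(\zeta)|\le2\},\qquad \zeta\in Z.$$
These compact sets are pairwise disjoint. For large $R$ they lie in an arbitrarily small neighbourhood of the roots of $p$, and so in $\mathbb D$. By Rouché's theorem, $q'$ then has exactly one zero in that neighbourhood. It is simple and of size $O(1/R)$, so it lies in the interior of $E_{\mathbf 1}$. Fix such an $R$.

Next fix the following:

- $\kappa\in(0,1)$ such that the mutual distances of the $E_\zeta$ exceed $4\kappa$;
- a common Lipschitz constant $C$ for $q|_{\mathbb D}$ and $\ell$;
- closed polydiscs $B_\zeta$ centred at the points $\zeta\in Z$, of radius less than $1/2$, so small that $|\ell(w)-\ell(\zeta)|<1$ and $\|w^d-\tilde w^d\|\ge\|w-\tilde w\|$ for $w,\tilde w\in B_\zeta$.

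Put
$$V=\{|z|<1,\ \|w\|<2\},\qquad Y=\bigcup_{\zeta\in Z} E_\zeta\times B_\zeta\subset V,$$
and define
$$f_a(z,w)=\big(Rp(z)+az+\ell(w),\ A(w^d-\mathbf 1)+\mathbf 1\big).$$
The top-degree part vanishes only at the origin, so $f_a\in\mathrm{End}_d^k$. Let $f=f_1$. Fix $A>4$ so large that $\kappa(A-1)\ge2C+1$ and $f^{-1}(\overline V)\subset\operatorname{int}Y$.

On $Y$, the Jacobian of $f$ is $q'(z)$ times a nonvanishing function. So there is a ball $\Omega\subset\mathrm{End}_d^k$ around $f$ in which every $g$ satisfies:

1. $g^{-1}(\overline V)\subset\operatorname{int}Y$;
2. $g(\overline V)\subset\mathbb C^k$, and $g-f$ is $1$-Lipschitz on $V$;
3. the critical points of $g$ in $Y$ form a $\kappa$-Lipschitz graph $z=c_g(w)$ over $B_{\mathbf 1}$.

For $g\in\Omega$, let $K_g=\bigcap_{n\ge0}g^{-n}(V)$. This is a totally invariant compact subset of $\operatorname{int}Y$. Applying (F1) to a measure supported in $V$ gives $J_g\subset K_g$.

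**Lemma 2.2.** *Let $g\in\Omega$.*

- *(a) $K_g$ contains at most one critical point.*
- *(b) At a fixed point of $g^n$ in $K_g$, at least $k-1$ eigenvalues of $Dg^n$ have modulus at least $2^n$.*
- *(c) $K_g$ contains at most one periodic orbit with an eigenvalue in $\mathbb D$.*

*Proof.* Call a vector $(\Delta z,\Delta w)$ *vertical* if $|\Delta z|\le\kappa\|\Delta w\|$. Suppose two points of $Y$ have vertical difference. Then $|\Delta z|\le4\kappa$, so they lie in the same set $E_\zeta\times B_\zeta$. The difference $(\Delta z',\Delta w')$ of their images under $g$ therefore satisfies
$$\|\Delta w'\|\ge(A-1)\|\Delta w\|,\qquad|\Delta z'|\le(2C+1)\|\Delta w\|.$$
So it is again vertical, and $\|\Delta w'\|\ge2\|\Delta w\|$.

If both points lie in $K_g$, we can iterate this forever. Since $K_g$ is bounded, *distinct points of $K_g$ never have vertical difference*. Together with property 3, this proves (a).

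The same estimates hold for tangent vectors at points of $K_g$. Suppose two eigenvalues of $Dg^n$, counted with multiplicity, had modulus less than $2^n$. The sum of their generalized eigenspaces would contain a nonzero vector with $z$-component $0$. This vector is vertical, so its length at least doubles at each iteration of $g$, a contradiction. This proves (b).

By (b) and Lemma 2.1, every orbit as in (c) attracts a critical point. That point lies in $K_g$, because $g^{-1}(V)\subset V$. Distinct orbits attract distinct points, so (c) follows from (a). ∎

We call an orbit as in (c) a *saddle*.

### 2.3. Stable maps are dense in $\Omega$

Let $\Omega_1$ be the open set of $g\in\Omega$ having a saddle in $K_g$, and let $\Omega_0=\Omega\setminus\overline{\Omega_1}$. Then $\Omega_0\cup\Omega_1$ is open and dense in $\Omega$. We show that $L$ is pluriharmonic on it.

Counting fixed points and eigenvalues with multiplicity, define
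$$L_n(g)=\frac1{n\,d^{kn}}\sum_{x\in K_g,\ g^n(x)=x}\ \ \sum_{\beta\in\operatorname{Spec}Dg^n(x)}\log^+|\beta|.$$
A periodic point lies in $K_g$ if and only if it lies in $V$, and none lies on $\partial V$. Hence $L_n$ is continuous. The $L_n$ are locally uniformly bounded, and $L_n\to L$ pointwise by (F2).

Let $\Sigma_n$ be the set of $g$ for which $g^n$ has a multiple fixed point. It is a proper algebraic subset of $\mathrm{End}_d^k$, since it does not contain the power map. Near any $g_0\in\Omega\setminus\Sigma_n$, the fixed points of $g^n$ move holomorphically. By Lemma 2.2(b), an eigenvalue of modulus $1$ is simple, so it also moves holomorphically. Thus near $g_0$,
$$L_n=(\text{pluriharmonic function})+\sum_j c_j\log^+|\gamma_j|.\tag{2.1}$$
Here $c_j>0$, and the $\gamma_j$ are the holomorphic eigenvalues with $|\gamma_j(g_0)|=1$. In particular $L_n$ is psh off $\Sigma_n$. Being continuous, it is psh on $\Omega$.

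If some $\gamma_j$ is nonconstant, the corresponding orbit becomes a saddle for parameters arbitrarily close to $g_0$. For $g_0\in\Omega_0$ this is impossible by definition. For $g_0\in\Omega_1$ it would create a second saddle, contradicting Lemma 2.2(c).

So $L_n$ is pluriharmonic on $(\Omega_0\cup\Omega_1)\setminus\Sigma_n$, and hence on $\Omega_0\cup\Omega_1$. The same then holds for the limit $L$. Thus $\mathrm{Bif}\cap\Omega$ is nowhere dense.

### 2.4. The square of $T_{\rm bif}$ vanishes on $\Omega$

We use the link between powers of $T_{\rm bif}$ and neutral orbits found by Bassanelli and Berteloot [BB]. Recall from [BT] that for continuous psh functions $u,v$, the current $dd^cu\wedge dd^cv$ is symmetric, is continuous under uniform limits, and gives no mass to proper analytic sets.

Off $\Sigma_n\cup\Sigma_m$, formula (2.1) writes $dd^cL_n\wedge dd^cL_m$ locally as a combination of currents
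$$S=dd^c\log^+|\gamma|\wedge dd^c\log^+|\gamma'|.$$
Each such $S$ is supported on $\{|\gamma|=|\gamma'|=1\}$. We claim that $S=0$.

If $d\gamma\wedge d\gamma'\equiv0$, this follows by approximating $\log^+|\cdot|$ uniformly by smooth subharmonic functions. Otherwise $\gamma$ and $\gamma'$ belong to distinct orbits. Near a point of $\operatorname{supp}S$ where $d\gamma\wedge d\gamma'\ne0$, both orbits could be made saddles at once, contradicting Lemma 2.2(c). So $S$ is supported on a proper analytic set, and again $S=0$.

It follows that $dd^c(L_m\,dd^cL_n)=0$ on $\Omega$. Letting $m\to\infty$ and using dominated convergence gives $dd^c(L\,dd^cL_n)=0$. By symmetry $dd^c(L_n\,dd^cL)=0$. Letting $n\to\infty$ gives $T_{\rm bif}^2=0$ on $\Omega$.

### 2.5. The map $f$ lies in $\mathrm{Bif}$

The point $x_0=(0,\mathbf 1)$ is fixed by $f_a$, with eigenvalues $a,Ad,\dots,Ad$. Take $a$ close to $1$ with $|a|>1$. We claim that $x_0\in J_{f_a}$.

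The projection of $J_{f_a}$ to the $w$-space is a compact subset of $\{\|w\|<2\}$. It is backward invariant under the base map. The inverse branch of the base map that fixes $\mathbf 1$ contracts $\{\|w\|<2\}$ to $\mathbf 1$. So $J_{f_a}$ meets the line $\{w=\mathbf 1\}$.

The intersection is a nonempty compact set, totally invariant under $Rp(z)+az$. This polynomial is not conjugate to $z^d$, since it has a fixed point of multiplier $a\notin\{0,d\}$. The intersection therefore contains its Julia set, and in particular the repelling point $0$. This proves the claim.

If $f$ were stable, (F3a) would continue $x_0$ as a repelling fixed point over a ball around $f$. Along the maps $f_a$, this continuation equals $x_0$ by the identity principle. But $x_0$ is not repelling for $a=1$. Hence $f\in\mathrm{Bif}$, and Theorem A is proved. ∎

## 3. A blender lemma

This section is a holomorphic version of the covering argument of Bonatti and Díaz [BD1].

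Use coordinates $(x,t,z)\in\mathbb C^s\times\mathbb C^c\times\mathbb C^u$ in a chart containing $2\overline B$, where $B$ is the unit polydisc. Let $g$ be an automorphism, or any holomorphic self-map if $s=0$.

A *covering system* is a finite family of injective holomorphic maps $\psi_i$ from a neighbourhood of $2\overline{\mathbb D}{}^c$ to $\mathbb C^c$. They must have Lipschitz constants less than $1$ and satisfy, for some $\rho\in(0,1)$,
$$\psi_i(\overline{\mathbb D}{}^c)\subset\mathbb D^c,\qquad \rho\overline{\mathbb D}{}^c\subset\bigcup_i\psi_i(\rho\mathbb D^c).$$

We say that $g$ *$\varepsilon$-realizes* the system if there are integers $n_i\geq1$ and maps $\Theta_i=(X_i,T_i,Z_i)$, holomorphic near $2\overline B$, with the following two properties.

- For $(x,t,z)\in2\overline B$, with $\Theta_i$ evaluated at $(x,t,z)$,
$$g^{n_i}(x,T_i,Z_i)=(X_i,t,z),\qquad\|\Theta_i-(0,\psi_i(t),0)\|<\varepsilon.$$
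- The sets $\Delta_i=\{(x,T_i,Z_i):(x,t,z)\in\overline B\}$ are pairwise disjoint, and $n_i$ is the first return time to $\overline B$ on $\Delta_i$.

By the implicit function theorem, this is an open condition on $g$.

Below, a *graph* over some of the variables means a holomorphic graph contained in $B$, over the whole unit polydisc in those variables.

**Lemma 3.1.** *For every covering system there is $\varepsilon>0$ such that every $g$ which $\varepsilon$-realizes it has a basic set $\Lambda$ of index $c+u$ with the following properties.*

- *(a) Every graph over $x$ meets $W^u(\Lambda)$ transversally. Every graph over $(t,z)$ meets $W^s(\Lambda)$ transversally.*
- *(b) Every graph $z\mapsto(\hat x(z),\hat t(z),z)$ with $\|\hat t(0)\|<\rho$ meets $W^s(\Lambda)$. If $s=0$, it meets $\Lambda$.*

*These properties persist for the continuation of $\Lambda$ under small perturbations of $g$.*

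*Proof.* Write $y=(t,z)$. By Cauchy's estimates, for small $\varepsilon$ each $\Theta_i$ is a contraction from $\overline B$ into $B$. So for every bi-infinite sequence of symbols $\omega$, the equations
$$(x_{m+1},y_m)=\Theta_{\omega_m}(x_m,y_{m+1})$$
have a unique solution in $\overline B^{\mathbb Z}$. Put $\pi(\omega)=(x_0,y_0)$, and let $\Lambda$ be the union of the orbits of these points. When $s=0$, use one-sided sequences; then $\Lambda$ is a repeller.

Tangent vectors before and after a return satisfy
$$\max(\|\delta x'\|,\|\delta y\|)\le\theta\max(\|\delta x\|,\|\delta y'\|)$$
for some $\theta<1$. Hence the cone $\|\delta x\|\le\|\delta y\|$ is invariant and expanded forwards, and the complementary cone is invariant and expanded backwards. So $\Lambda$ is hyperbolic of index $c+u$.

The condition on the $\Delta_i$ shows that $g|_\Lambda$ is conjugate to a finite tower over a full shift. This is a transitive subshift of finite type. So $\Lambda$ has local product structure and is a basic set. The construction depends continuously on $g$, so it gives the hyperbolic continuation.

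Prescribing $x_0$ and the future symbols shows that local stable manifolds are graphs over $x$. Likewise, local unstable manifolds are graphs over $y$. In both cases the graphing map has relatively compact image. A holomorphic self-map of a polydisc with relatively compact image has an attracting fixed point. Applying this to the composition of two graphing maps gives (a).

For (b), compactness gives $\rho'<\rho$ such that the sets $\psi_i(\rho'\mathbb D^c)$ still cover $\rho\overline{\mathbb D}{}^c$. Choose $i$ and $t_0\in\rho'\mathbb D^c$ with $\psi_i(t_0)=\hat t(0)$. For $z'\in\mathbb D^u$, consider the equations in $(t',z)$
$$T_i(\hat x(z),t',z')=\hat t(z),\qquad Z_i(\hat x(z),t',z')=z.$$
They are an $\varepsilon$-perturbation of the system $\psi_i(t')=\hat t(z)$, $z=0$, which has the nondegenerate solution $(t_0,0)$. Cauchy's estimates on $\|z\|\le1/2$ are uniform over all graphs. So for $\varepsilon$ small, independently of the graph, there is a solution that is holomorphic in $z'$ and $O(\varepsilon)$-close to $(t_0,0)$.

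Thus the branch $i$ maps a piece of the graph, lying over $\|z\|\le\varepsilon$, onto a new graph satisfying the hypothesis of (b). By induction and compactness, some point of the original graph follows an infinite sequence of branches. This point lies on a local stable manifold of $\Lambda$. When $s=0$, these manifolds are points of $\Lambda$. ∎

## 4. Proof of Theorem C

Our analysis of returns near a cycle follows the approach of [BD2, LT]. What is special to the complex setting is that the products $\lambda^n\gamma^m$ of the central multipliers can be dense in $\mathbb C^*$. This removes the sign obstructions of the real theory.

### 4.1. Passing near a saddle

Let $F_\mu$ be a holomorphic family of local biholomorphisms with a hyperbolic fixed point. Suppose $F_0$ has a *leading* unstable eigenvalue $\lambda$: a simple one whose modulus is strictly smaller than that of all other unstable eigenvalues. Let $\lambda(\mu)$ be its continuation.

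Choose coordinates $(x,v)$, holomorphic in $\mu$, in which $W^s_{\rm loc}=\{v=0\}$ and $W^u_{\rm loc}=\{x=0\}$. Use adapted norms. We recall the standard boundary value description of orbits near a saddle. For small $\delta$ and $\mu$, all $\|x\|,\|v\|<\delta$, and all $n$, there is a unique orbit segment $(x_i,v_i)_{0\le i\le n}$ in the $\delta$-neighbourhood with $x_0=x$ and $v_n=v$. It is holomorphic in $(\mu,x,v)$, and for some $\theta<1$,
$$\|x_i\|\le\theta^i\delta,\qquad\|v_i\|\le\theta^{n-i}\delta.$$

**Lemma 4.1.** *For small $\delta$ there are a holomorphic function $\xi(v)$ and a holomorphic vector $e(x)$, with $d\xi$ and $e$ nowhere zero, such that*
$$\lambda(\mu)^nv_0\longrightarrow\xi(v)\,e(x)$$
*uniformly as $n\to\infty$ and $\mu\to0$.*

*Proof.* Write $o_i=(x_i,v_i)$. Since $\{v=0\}$ is invariant, $\lambda(\mu)v_i=M_\mu(o_i)v_{i+1}$ for a holomorphic matrix function $M_\mu$. After a linear change of $v$, we may assume $M_\mu(0)=\operatorname{diag}(1,M'_\mu)$, with $\|M'_\mu\|\le\theta$ and $\|M_\mu(0)\|=1$. Then
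$$\lambda(\mu)^nv_0=M_\mu(o_0)\cdots M_\mu(o_{n-1})\,v,\qquad\|M_\mu(o_i)-M_\mu(0)\|\le C\delta(\theta^i+\theta^{n-i}).$$
All partial products are therefore uniformly bounded. Replacing the factors with $l\le i<n-l$ by $M_\mu(0)$ changes the product by $O(\theta^l)$.

Fix $l$, and let $n\to\infty$ and $\mu\to0$. The middle product tends to $e_1e_1^*$, the projection onto the first axis. The first $l$ and last $l$ factors tend to the values of $M_0$ at the points $o_i^+=F_0^i(x,0)$ and $o_i^-=F_0^{-i}(0,v)$. Letting $l\to\infty$ gives the result, with
$$e(x)=\lim_l M_0(o_0^+)\cdots M_0(o_{l-1}^+)e_1,\qquad \xi(v)=\lim_l e_1^*M_0(o_l^-)\cdots M_0(o_1^-)v.$$
Both limits exist because successive terms differ by $O(\theta^l)$. Finally $e(0)=e_1$ and $d\xi(0)=e_1^*$, so neither vanishes for small $\delta$. ∎

The function $\xi$ is the Koenigs function on $W^u_{\rm loc}$: it satisfies $\xi\circ F_0=\lambda\xi$. The vector $e$ spans the least expanded normal direction along $W^s_{\rm loc}$.

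### 4.2. Nondegenerate cycles

Let $P,Q$ be hyperbolic periodic points of indices $u+1,u$, in dimension $N=s+1+u$. A cycle between them is given by a full orbit from the orbit of $Q$ to that of $P$, and a full orbit in the other direction. Let $\Gamma$ be the union of these four orbits. We assume that $f$ is a local biholomorphism at every point of $\Gamma$.

Choose points $a,b$ on the first connecting orbit and $q^-,q$ on the second, together with iterates $G,H$ of $f$, such that
$$a\in W^u_{\rm loc}(Q),\quad b=G(a)\in W^s_{\rm loc}(P),\quad q^-\in W^u_{\rm loc}(P),\quad q=H(q^-)\in W^s_{\rm loc}(Q).$$
A family *breaks* the cycle if the intersection of $G_\mu(W^u_{\rm loc}(Q))$ and $W^s_{\rm loc}(P)$ near $b$ does not persist for all small $\mu$.

Suppose the return map at $P$ has a leading unstable eigenvalue $\lambda$, and the inverse of the return map at $Q$ has a leading unstable eigenvalue $1/\gamma$. Lemma 4.1 then gives the following objects.

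- At $P$: coordinates $(x,v)\in\mathbb C^s\times\mathbb C^{u+1}$, a function $\xi(v)$ and a vector $e_P(x)$.
- At $Q$: stable and unstable coordinates $(p,r)\in\mathbb C^{s+1}\times\mathbb C^u$, a function $\eta(p)$ and a vector $e_Q(r)$. Orbit segments with $p_0=p$ and $r_m=r$ satisfy $r_0\to0$ and $\gamma(\mu)^{-m}p_m\to\eta(p)e_Q(r)$.

**Definition 4.2.** The cycle is *nondegenerate* if $\lambda$ and $\gamma$ exist and the following conditions hold.

**(N1)** The set $\{\lambda^n\gamma^m:n,m\ge0\}$ is dense in $\mathbb C^*$.

**(N2)** Each of the following four pairs of subspaces is complementary:

- $DG(T_aW^u(Q))$ and $T_bW^s(P)+\mathbb Ce_P$;
- $DG(T_aW^u(Q)+\mathbb Ce_Q)$ and $T_bW^s(P)$;
- $DH(\ker d\xi)$ and $T_qW^s(Q)$, where $\ker d\xi\subset T_{q^-}W^u(P)$;
- $DH(T_{q^-}W^u(P))$ and $\ker d\eta\subset T_qW^s(Q)$.

Then $H(W^u_{\rm loc}(P))\cap W^s_{\rm loc}(Q)$ is a smooth curve $\mathcal C$ near $q$. Both $\xi\circ H^{-1}$ and $\eta$ are local coordinates on it.

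**(N3)** The numbers $\xi_*=\xi(q^-)$ and $\eta_*=\eta(q)$ are nonzero, and
$$\alpha=\frac{d\log\eta|_{\mathcal C}}{d\log(\xi\circ H^{-1})|_{\mathcal C}}(q)\quad\text{satisfies}\quad|\alpha|\ne1.$$

Write $\log\gamma=\beta_1\log\lambda+2\pi i\beta_2$ with $\beta_1,\beta_2$ real. By Kronecker's theorem, (N1) holds when $1,\beta_1,\beta_2$ are rationally independent. This is a residual condition on $(\lambda,\gamma)$. Under (N1), every $\tau\in\mathbb C^*$ is a limit of products $\lambda^n\gamma^m$ with $n,m\to\infty$.

Passing to the inverse of an automorphism exchanges $P$ and $Q$ and replaces $\alpha$ by $1/\alpha$. So in proving Theorem C we may assume $|\alpha|>1$.

### 4.3. The matching equation

Write $G_\mu=(G^x_\mu,G^v_\mu)$. By (N2), the image of $\partial_rG_0^v(a)$ is a hyperplane $\ker\ell$ in $\mathbb C^{u+1}$. Choose a linear map $\ell':\mathbb C^{u+1}\to\mathbb C^u$ that is injective on $\ker\ell$. For small $(\mu,p,v)$, the equation $\ell'(G^v_\mu(p,r)-v)=0$ has a unique solution $r=R_\mu(p,v)$ near $r(a)$. Put
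$$S_\mu(p,v)=\ell\big(G^v_\mu(p,R_\mu(p,v))-v\big),\qquad\sigma(\mu)=S_\mu(0,0).$$
The family breaks the cycle exactly when $\sigma\not\equiv0$. As $(\mu,p,v)\to0$,
$$S_\mu(p,v)=\sigma(\mu)+\ell(\partial_pG_0^v(a)\,p)-\ell(v)+o(\|p\|+\|v\|).$$
By (N2), $\ell(e_P(b))$ and $\ell(\partial_pG^v_0(a)\,e_Q(a))$ are nonzero. Rescale $e_P,e_Q$ so that both equal $1$, and rescale $\xi,\eta$ inversely. This does not change $\alpha$.

Take a segment of length $m$ near $Q$ with boundary data $(p,r)$, and a segment of length $n$ near $P$ with boundary data $(x,v)$. They are joined by $G_\mu$ when
$$r=R_\mu(p_m,v_0),\qquad x=G^x_\mu(p_m,R_\mu(p_m,v_0)),\qquad S_\mu(p_m,v_0)=0.$$
As $m,n\to\infty$ and $\mu\to0$, the right sides of the first two equations tend uniformly to the constants $r(a)$ and $x(b)$. These two equations therefore determine $(r,x)$ holomorphically in terms of $(\mu,p,v)$. By Lemma 4.1, the third equation becomes
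$$\sigma(\mu)+\gamma(\mu)^m\big(\eta(p)+o(1)\big)-\lambda(\mu)^{-n}\big(\xi(v)+o(1)\big)=0.\tag{4.1}$$
The error terms are holomorphic and tend to $0$ uniformly.

The same argument describes orbits in $W^u(Q)$: put $p_m=0$ and omit the second term. For orbits in $W^s(P)$, put $v_0=0$ and omit the third term.

### 4.4. A blender for $f_0$

Near $q$, consider the following three functions: the $x$-coordinate of $H^{-1}$, the function $y=\log(\xi(v\circ H^{-1})/\xi_*)$, and $z=r$. By (N2), $(x,y,z)$ is a coordinate system. In it, $W^u(P)=\{x=0\}$ and $W^s(Q)=\{z=0\}$ locally.

On $\mathcal C$, write $\eta=\eta_*\exp h(y)$, so that $h(0)=0$ and $h'(0)=\alpha$. Replace $y$ by
$$t=h^{-1}\big(\log(\eta(x,y,0)/\eta_*)\big).$$
Then $t=y$ on $\{x=0\}$, and
$$\xi\circ H^{-1}=\xi_*\exp t\ \text{ on }\{x=0\},\qquad\eta=\eta_*\exp h(t)\ \text{ on }\{z=0\}.$$

Take $\delta_1$ small, so that $h^{-1}$ is $\theta$-Lipschitz on $4\delta_1\mathbb D$ for some $\theta<1$. Take $\rho<1-\theta$ so small that $|h(w)|<\delta_1$ for $|w|\le\rho\delta_1$. For such $w$, put
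$$\psi_w(t)=h^{-1}(t+h(w)).$$
Then $\psi_w(0)=w$, and $\psi_w$ maps $\delta_1\overline{\mathbb D}$ into $\delta_1\mathbb D$. The open sets $\psi_w(\rho\delta_1\mathbb D)$ cover $\rho\delta_1\overline{\mathbb D}$. A finite subcover gives a covering system, once we identify the polydisc of radius $\delta_1$ with $B$ by scaling.

For each chosen $w$, let $m,n\to\infty$ with
$$\lambda^n\gamma^m\to\tau=(\xi_*/\eta_*)\exp(-h(w)).$$
Consider orbits of $f_0$ that start at $(x,t,z)$, make $m$ turns near $Q$ and $n$ turns near $P$, and return at $(x',t',z')$. Here $p$ is a function of the starting point, and $v$ is a function of the end point. These orbits are the solutions of
$$z=r_0,\qquad x'=x_n,\qquad\text{and (4.1) with }\mu=0.$$
After multiplying (4.1) by $\lambda^n$, this system converges to
$$z=0,\qquad x'=0,\qquad\tau\eta(p)=\xi(v).$$
Given $(x,t',z')$, the limit system has the nondegenerate solution $(x',t,z)=(0,\psi_w(t'),0)$. The implicit function theorem gives maps $\Theta_w$ as in Section 3, with $\varepsilon$ as small as we wish.

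The points $a$ and $q$ are isolated in $\Gamma$. For $\delta_1$ small and $m,n$ large, the orbit segments above follow $\Gamma$ closely. They pass near $a$ exactly once, and near $q$ only at their endpoints. So they are first returns, and the orbit determines $(m,n)$. Distinct branches therefore have disjoint domains.

Fix large pairs $(m,n)$. Lemma 3.1 gives a basic set $\Lambda$ of index $u+1$, for $f_0$ and for all nearby maps.

### 4.5. Connecting the blender to both saddles

By (N1), choose $N_j,M_j\to\infty$ with $\lambda^{N_j}\gamma^{M_j}\to-\xi_*/\eta_*$. Restrict to a parameter disc through $0$ on which $\sigma\not\equiv0$. Choose $\mu_j\to0$ in it with
$$\sigma(\mu_j)=\xi_*\lambda^{-N_j}.$$
Since $\sigma$ vanishes to finite order, $\mu_j$ is exponentially small in $N_j$. Also $M_j=O(N_j)$. Hence
$$\lambda(\mu_j)^{N_j}\sigma(\mu_j)\to\xi_*,\qquad\gamma(\mu_j)^{-M_j}\sigma(\mu_j)\to-\eta_*.$$

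For orbits in $W^u(Q)$ with $n=N_j$, the rescaled equation (4.1) converges to $\xi(v)=\xi_*$. So for $f_{\mu_j}$, the manifold $W^u(Q)$ contains a graph over $z$ converging to $\{x=0,\ t=0\}$.

For orbits in $W^s(P)$ with $m=M_j$, the rescaled equation converges to $\eta(p)=\eta_*$. So $W^s(P)$ contains a graph over $x$ converging to $\{t=0,\ z=0\}$.

Finally, $W^u(P)$ and $W^s(Q)$ contain graphs converging to $\{x=0\}$ and $\{z=0\}$. All four graphs persist under small perturbations of $f_{\mu_j}$.

Let $j$ be large. By Lemma 3.1(b), $W^u(Q)$ meets $W^s(\Lambda)$. By Lemma 3.1(a), $W^u(\Lambda)$ meets $W^s(Q)$, and $\Lambda$ is homoclinically related to $P$. These statements hold for all maps near $f_{\mu_j}$. This proves part 1.

### 4.6. Robust bifurcations of endomorphisms

In part 2 we have $s=0$, and $\mu$ ranges over a small ball $U\subset\mathrm{End}_d^k$. Lower semicontinuity and backward invariance of $J_\mu$ give $P_\mu\in J_\mu$ for $\mu\in U$.

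Fix $j$ large, and a small neighbourhood $U_j\subset U$ of $\mu_j$ on which the conclusions of §4.5 hold. For $\mu\in U_j$, the box $B$ contains an iterated preimage of $P_\mu$, so it meets $J_\mu$. We show that every $\mu'\in U_j$ lies in $\mathrm{Bif}$. As in [GTV], we transfer the intersection with the blender from $W^u(Q)$ to the postcritical set.

*The intersection is not persistent.* Let $I_\mu$ be the inverse branch from $B$ to a neighbourhood of $a$ that goes backwards through $H_\mu$, then $N_j$ turns near $P$, then $G_\mu$. It is defined for all $\mu\in U$. By §4.5 there is a sequence $\omega$ for which the holomorphic function
$$\mathcal F(\mu)=p\big(I_\mu(\pi_\mu(\omega))\big),\qquad\mu\in U,$$
vanishes at $\mu'$. If $\mathcal F(0)=0$, then (4.1) would give $\xi(v)+o(1)=0$ at a point of $H^{-1}(B)$. For large $j$ this is impossible, uniformly in $\omega$. Hence $\mathcal F\not\equiv0$.

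*The postcritical set accumulates on $W^u(Q)$.* By Lemma 2.1, some postcritical hypersurface meets the curve $W^s_{\rm loc}(Q)$ at a point $(p_*,0)$. By hypothesis the intersection is isolated, of some multiplicity $l\geq1$. Let $\Psi_\mu(p,r)=0$ be a local equation for this hypersurface. We may assume that $U$ was chosen small enough for what follows.

For large $m$, the equation $\Psi_\mu(p,r_0(p,r))=0$ has $l$ roots $p^{(1)},\dots,p^{(l)}$ near $p_*$. Put
$$\Psi_{m,\mu}(p,r)=\prod_{i=1}^l\big(p-p_m(p^{(i)},r)\big).$$
This is holomorphic in $(\mu,p,r)$. Its zeros are postcritical points of $f_\mu$, and it tends uniformly to $p^l$ as $m\to\infty$.

*Conclusion.* Suppose $\mu'$ is stable. By (F3b), near $\mu'$ there is a holomorphic point $\chi(\mu)\in B$ that avoids the grand orbit of the critical set. So do the points
$$\chi_m(\mu)=\Theta_{\omega_0}\circ\dots\circ\Theta_{\omega_m}(\chi(\mu)),$$
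which converge uniformly to $\pi_\mu(\omega)$. The functions $\Psi_{m,\mu}(I_\mu(\chi_m(\mu)))$ therefore have no zeros near $\mu'$. They converge to $\mathcal F^l$, which vanishes at $\mu'$ but not identically. This contradicts Hurwitz's theorem. So $U_j\subset\mathrm{Bif}$, which proves part 2. ∎

## 5. Proof of Theorem B

By Theorem C, it suffices to make the cycle nondegenerate and to find a family that breaks it. We do both by composing with polynomial shears close to the identity.

**Localizing shears.** The set $\Gamma$ is compact and countable. Let $y_1=P$ and $y_2=Q$. Let $y_3$ lie on the orbit from $Q$ to $P$, and $y_4$ on the orbit from $P$ to $Q$. Partition $\Gamma$ into relatively open compact sets $\Gamma_0,\dots,\Gamma_4$ such that:

- $y_i$ is the only periodic point in $\Gamma_i$, for $i=1,2$;
- $\Gamma_i=\{y_i\}$, for $i=3,4$.

A generic linear form is injective on $\Gamma$. So we can choose finitely many pairs $(\ell,v)$, with $\ell$ a linear form injective on $\Gamma$ and $v\in\ker\ell$, such that the vectors $v$ span $\mathbb C^N$ and the maps $v\otimes\ell$ span $\mathfrak{sl}_N$.

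For each $\ell$, cover $\ell(\Gamma)$ by the interiors of finitely many disjoint closed squares, each meeting only one of the sets $\ell(\Gamma_i)$. To do this, take a fine grid avoiding the countable set $\ell(\Gamma)$ and shrink its squares slightly. By Runge's theorem, there are disjoint neighbourhoods $W_i$ of the $\Gamma_i$ such that, on $W=\bigcup W_i$, each indicator $1_{W_i}$ is a uniform limit of polynomials in $\ell$.

Consequently the vector fields
$$1_{W_i}\,(\ell-\ell(y_i))\,v\quad(1\le i\le4),\qquad 1_{W_i}\,v\quad(i=3,4)$$
are uniform limits on $W$ of fields $\phi(\ell)v$ with $\phi$ a polynomial. The flow of such a field consists of the polynomial shears $y\mapsto y+\mu\,\phi(\ell(y))v$, which have Jacobian $1$.

Compose these flows with independent times. We get holomorphic families $\Phi^{(n)}_\mu$ of polynomial automorphisms with $\Phi^{(n)}_0=\mathrm{id}$. As $n\to\infty$ they converge near $\Gamma$, uniformly for small $\mu$, to a piecewise affine family $\Phi^{(\infty)}_\mu$. The limit family realizes, independently, all elements of $SL_N$ near the identity at each $y_i$, and all small translations at $y_3$ and $y_4$.

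**Keeping the cycle.** Take the local invariant manifolds so small that the objects of §4.2 depend only on the map near $\Gamma$, and that the transitions $G,H$ pass through $y_3,y_4$. For $\Phi^{(n)}_\mu\circ f$, these objects depend holomorphically on $\mu$ and converge as $n\to\infty$.

In the straightening charts, impose the equations $G_\mu(a)=b$ and $H_\mu(q^-)=q$. For $n=\infty$ they have maximal rank, thanks to the translations. So for large $n$ they define connected submanifolds $\mathcal Z_n\ni0$, converging to $\mathcal Z_\infty$, along which the cycle persists.

Along $\mathcal Z_\infty$ we can make two kinds of change:

- multiply the derivatives of the return maps at $P$ and $Q$ by any elements of $SL_N$ near the identity;
- multiply $DG(a)$ and $DH(q^-)$ by any such elements, leaving the local objects at $P$ and $Q$ unchanged.

If a holomorphic function of these data is nonconstant on $\mathcal Z_\infty$, or is a submersion at $0$, the same holds on $\mathcal Z_n$ for large $n$. We may then fix $n$ and take $\mu\in\mathcal Z_n$ arbitrarily small.

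**Three perturbations.** We apply this construction three times, each time starting from the map just obtained. The conditions reached in the first two steps are open.

1. The classes in $PGL_N$ of the derivatives at $P$ and $Q$ vary submersively. So we can give the eigenvalues at each point distinct moduli. Now $\lambda,\gamma,\xi,\eta,e_P,e_Q$ are defined.

2. Each condition in (N2) is the nonvanishing of a determinant. None of these determinants vanishes identically when $DG$ and $DH$ are varied by $SL_N$. So we can achieve (N2). Moving $q$ slightly along $\mathcal C$ then gives $\xi_*\eta_*\ne0$.

3. The pair $(\lambda,\gamma)$ varies submersively. The number $\alpha$ is also nonconstant. Indeed, compose $DH$ with an element of $SL_N$ that preserves the splitting $\ker d\eta\oplus T_q\mathcal C\oplus DH(\ker d\xi)$ and multiplies $T_q\mathcal C$ by $\beta$. This multiplies $\alpha$ by $\beta$. So we can achieve the residual condition (N1) together with $|\alpha|\ne1$.

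The cycle is now nondegenerate. In the last step, the translations at $y_3$ give $d\sigma(0)\ne0$ for $n=\infty$. Hence $d\sigma\neq0$ near $0$ for large $n$, and the full family $\Phi_\mu^{(n)}\circ f$ breaks the cycle. Theorem C now applies. ∎

## 6. Proof of Theorem D

Put $u=i$, $c=j-i$ and $s=N-j$. All three are at least $1$.

### 6.1. Two affine maps

Choose $(\lambda,\gamma)$ within $10^{-3}$ of $(-2,1/2)$ and satisfying (N1). Let
$$\varphi_0(t)=\gamma t,\qquad\varphi_1(t)=1+\lambda(t-1),\qquad\Delta=\varphi_1-\varphi_0.$$
The only zero of $\Delta$ is a point $t_*$ close to $6/5$.

Let $D$ be the disc of centre $3$ and radius $1/100$. Write $2D$ and $\frac12D$ for the concentric discs of twice and half the radius. Finitely many of the maps
$$\psi_w(t)=3+w+\tfrac13(t-3),\qquad|w|\le1/200,$$
form a covering system on $D$ with $\rho=1/2$. This remains true after small changes of their coefficients.

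We approximate the maps $\psi_w^{-1}$ by words of *equal length* in $\varphi_0,\varphi_1$. Note that
$$\varphi_0^m\varphi_1^n(t)=\gamma^m+\lambda^n\gamma^m(t-1).$$
For each chosen $w$, take large $m_w,n_w$ with $\lambda^{n_w}\gamma^{m_w}$ close to $1/(1+w)$. Then take much larger $m_*,n_*$ with $\lambda^{n_*}\gamma^{m_*}$ close to $3$. The word
$$\mathcal W_w=\varphi_0^{m_*-m_w}\varphi_1^{n_*-n_w}\varphi_0^{m_w}\varphi_1^{n_w}$$
has length $m_*+n_*$. It is as close as we wish to
$$3(1+w)\Big(\frac{t-1}{1+w}-1\Big)=\psi_w^{-1}(t).$$
So the maps $\mathcal W_w^{-1}$ form a covering system.

Follow a point $t\in\mathcal W_w^{-1}(2\overline D)$ through the word. We have $|t-3|<0.02$, and $\tilde t=\varphi_0^{m_w}\varphi_1^{n_w}(t)$ satisfies $|\tilde t-2|<0.04$. Each intermediate value is $\tilde t$ or, for some $l\ge1$, one of
$$1+\lambda^l(t-1),\qquad\gamma^{-l}\tilde t,\qquad1+\lambda^l(\tilde t-1),\qquad\gamma^{-l}\mathcal W_w(t).$$
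Each of these values is within $0.2$ of $-3$, $-1$ or $2$, or has modulus greater than $3.8$. So all intermediate values stay away from both $\overline D$ and $t_*$.

### 6.2. The quadratic automorphism

For $\varepsilon\ne0$, define $F_\varepsilon(x,t,z)=(x',t',z')$ on $\mathbb C^s\times\mathbb C^c\times\mathbb C^u$ by
$$\begin{aligned}
x'&=(z_1,\ \varepsilon x_2,\dots,\varepsilon x_s),\\
t'&=(t_2,\dots,t_c,\ \gamma t_1+z_1/\varepsilon),\\
z'&=\big(x_1+\varepsilon^{-3}z_1(z_1-\varepsilon\Delta(t_1)),\ z_2/\varepsilon,\dots,z_u/\varepsilon\big).
\end{aligned}$$
One recovers $z_1$, then $t_1$, then $x_1$ polynomially from the image. So $F_\varepsilon$ is a polynomial automorphism of degree $2$.

With $y=z_1/\varepsilon$, one step of $F_\varepsilon$ is equivalent to
$$\begin{gathered}
x'=\varepsilon(y,x_2,\dots,x_s),\qquad z=\varepsilon(y,z_2',\dots,z_u'),\\
t'=(t_2,\dots,t_c,\gamma t_1+y),\qquad y\,(y-\Delta(t_1))=\varepsilon(z_1'-x_1).
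\end{gathered}$$
These equations are holomorphic at $\varepsilon=0$. There, for $t_1\ne t_*$, the last one has the two simple roots $0$ and $\Delta(t_1)$. They give
$$x'=0,\qquad z=0,\qquad t'=(t_2,\dots,t_c,\varphi_\iota(t_1)),\quad\iota\in\{0,1\}.$$
So $c$ consecutive steps with symbols $\iota_1,\dots,\iota_c$ act on $t$ as $\varphi_{\iota_1}\times\dots\times\varphi_{\iota_c}$.

Fix a finite itinerary along which $t_1$ avoids $t_*$. Prescribe $x$ at the start, $z$ at the end, and $t$ at either end. The implicit function theorem gives an orbit segment of $F_\varepsilon$ with these data. As $\varepsilon\to0$ it converges to the solution for $\varepsilon=0$, uniformly on compact sets of data.

**The blender.** Take the box $\mathbb D^s\times D^c\times\mathbb D^u$. The products $\mathcal W_{w_1}^{-1}\times\dots\times\mathcal W_{w_c}^{-1}$ form a covering system on $D^c$. Since the words have equal length, interleaving them gives an itinerary for each product. This yields the maps $\Theta$ of Section 3, with error tending to $0$ as $\varepsilon\to0$.

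These branches are first returns, because at every intermediate time some coordinate of $t$ is away from $\overline D$. Their domains are disjoint, because $y$ cannot be close to both $0$ and $\Delta(t_1)$. For small $\varepsilon$, Lemma 3.1 gives a basic set $\Lambda$ of index $u+c=j$.

**The saddle.** The origin $Q$ is fixed. Consider the itinerary $0^c$, with $(x,t)$ prescribed at the start and $\|t\|\le1.1$. The resulting boundary value map converges to $(0,\gamma t,0)$. Apply the contraction argument of Lemma 3.1, with $t$ now among the stable variables. It shows that $Q$ is hyperbolic of index $u=i$. It also shows that the local stable and unstable manifolds of $Q$ in the unit polydisc converge to $\{z=0\}$ and $\{x=0,\ t=0\}$.

**The connections.** The itinerary $1^c$ carries part of $W^u_{\rm loc}(Q)$ onto a graph over $z$ close to
$$\{x=0,\ t=(1-\lambda,\dots,1-\lambda)\}.$$
Since $1-\lambda\in\frac12D$, Lemma 3.1(b) gives $W^u(Q)\cap W^s(\Lambda)\ne\emptyset$.

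The discs $\overline D$ and $\gamma\overline D$ avoid $t_*$, and $\gamma^2\overline D\subset\mathbb D$. Pulling back $W^s_{\rm loc}(Q)$ along the itinerary $0^{2c}$ therefore gives a graph over $(x,t)\in\mathbb D^s\times D^c$ close to $\{z=0\}$. Lemma 3.1(a) gives $W^u(\Lambda)\cap W^s(Q)\ne\emptyset$.

For a fixed small $\varepsilon\neq0$, both graphs and the hypotheses of Lemma 3.1 persist under small perturbations of $F_\varepsilon$. The cycle is therefore robust. ∎

## 7. A remaining question

We have not characterized $\overline{\operatorname{int}\mathrm{Bif}}$. Theorems A and C suggest a replacement for Dujardin's question: are maps with a heterodimensional cycle through a repelling point of $J_g$ dense in $\operatorname{int}\mathrm{Bif}$?
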